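# Convexity in the pants graph: Farey retractions, and counterexamples to the Aramayona–Parlier–Shackleton conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aramayona, Parlier and Shackleton proved that Farey subgraphs of the pants graph are totally geodesic, and conjectured the same for every embedded pants graph. We strengthen their theorem by showing that every Farey subgraph is a 1-Lipschitz retract, and we prove their conjecture for the seven-holed sphere. We then show that the conjecture is false for all but finitely many surfaces. In genus $g$, distances can be distorted by a factor of order $\log g$.

## 1. Introduction

Let $\Sigma=S_{g,n}$ be the compact connected orientable surface of genus $g$ with $n$ boundary components, called *holes*. Let $\mathcal P(\Sigma)$ be its pants graph, with metric $d$. For a multicurve $Q$, the *stratum* $\mathcal P_Q$ is the subgraph spanned by the pants decompositions containing $Q$. Its own path metric is $d_Q$. A subgraph is *totally geodesic* if it contains every geodesic between two of its vertices.

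### Previous results

The Farey subgraphs of $\mathcal P(\Sigma)$ are the strata for which $Q$ has one curve fewer than a pants decomposition. Aramayona, Parlier and Shackleton [APS1] proved that they are totally geodesic. They left open whether there is a distance non-increasing projection onto such a subgraph.

They also conjectured that every simplicial embedding of one pants graph in another has totally geodesic image. By Aramayona [A], this is equivalent to saying that every stratum is totally geodesic. To my knowledge, the best previous results are that $\mathcal P_Q$ is totally geodesic in the following cases.

* Every component of $\Sigma\setminus Q$ is a pair of pants, a four-holed sphere or a one-holed torus. This is due to Taylor and Zupan [TZ]; special cases appear in [APS2] and [E].
* Only one component of $\Sigma\setminus Q$ is not a pair of pants, and it has the same genus as $\Sigma$. This is due to Aramayona, Lecuire, Parlier and Shackleton [ALPS].

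Together these give the conjecture for $S_{0,n}$ with $n\le6$ and for $S_{1,n}$ with $n\le2$.

### New results

The first theorem strengthens the main theorem of [APS1] and answers the projection question.

**Theorem A.** *For every Farey subgraph $\mathcal F\subset\mathcal P(\Sigma)$ there is a 1-Lipschitz retraction $\mathcal P(\Sigma)\to\mathcal F$, sending vertices to vertices, that collapses every edge with exactly one endpoint in $\mathcal F$.*

Such a retraction strictly shortens every path that leaves $\mathcal F$ and returns, so it implies that $\mathcal F$ is totally geodesic.

**Theorem B.** *If a curve $c\subset\Sigma$ bounds a disc with three holes, then $\mathcal P_c$ is totally geodesic. Consequently the conjecture holds for $S_{0,7}$.*

The remaining theorems disprove the conjecture.

**Theorem C.** *Let $g\ge1$ and $2g-2+n\ge4$. Then $\mathcal P(S_{g,n})$ has a stratum $\mathcal P_Q\cong\mathcal P(S_{0,6})$ that is not isometrically embedded. For every $m\ge1$ it contains vertices $P,P'$ with*
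$$d(P,P')\le120m+6,\qquad d_Q(P,P')\ge124m.$$

**Theorem D.** *There is $\varepsilon>0$ such that the following holds for all large $g$ and all $n$. Some stratum of $\mathcal P(S_{g,n})$, which is the pants graph of a connected subsurface, contains pairs $P,P'$ with $d_Q(P,P')$ arbitrarily large and*
$$d_Q(P,P')\ge\varepsilon\log g\cdot d(P,P').$$

**Theorem E.** *There is $n_0$ such that, for all $n\ge n_0$, some stratum of $\mathcal P(S_{0,n})$ is not isometrically embedded.*

The conjecture is therefore undecided only for $S_{1,3}$, $S_{2,0}$, $S_{2,1}$ and the spheres $S_{0,n}$ with $8\le n<n_0$. Our value of $n_0$ is very large.

Lecuire observed that the conjecture is equivalent to the finiteness of the set of geodesics between any two vertices [ALPS]. So on every surface in Theorems C and E, *some two pants decompositions are joined by infinitely many geodesics*. Indeed, some geodesic leaves a stratum $\mathcal P_c$ containing its endpoints, and we can apply powers of the Dehn twist about $c$ to it.

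**Ideas used from elsewhere.** Forgetful maps are used as in [ALPS]. Lemma 1 rests on the annular projections of Masur and Minsky [MM]. Lemma 2 is a version of the encoding argument of Sleator, Tarjan and Thurston [STT]. The count in §7 is in the spirit of Guth, Parlier and Young [GPY]. The idea in §8 of making one move do two jobs is inspired by Li, Tromp and Zhang [LTZ], who showed that shortest paths between labelled trees need not preserve common splits.

## 2. Slopes

We represent curves by geodesics for a fixed hyperbolic metric. The *support* of an elementary move is the four-holed sphere or one-holed torus in which it takes place. Adjacent pants decompositions cross at most twice.

Let $Y$ be a four-holed sphere or a one-holed torus. Its curves correspond to slopes in $\mathbb Q\cup\{\infty\}$. Two slopes are adjacent in the Farey graph $\mathcal P(Y)$ when $\Delta(p/q,r/s)=|ps-qr|$ equals 1. The slope of an essential arc is that of the unique curve disjoint from it. For a multicurve $R$ in a surface containing $Y$, let $\pi(R)$ be the set of slopes of the essential arcs and curves of $R\cap Y$. This set is nonempty if $R$ is a pants decomposition.

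On a four-holed sphere, an arc is a *seam* if it joins different holes, and a *wave* otherwise. We use the following standard facts; for (S1) see [TZ, Lemma 3.1].

* **(S1)** Disjoint arcs have equal or adjacent slopes, with one exception: two non-parallel seams joining the same two holes of a four-holed sphere have $\Delta=2$.
* **(S2)** On a four-holed sphere, a curve meets a seam $\Delta$ times, and meets a wave or another curve $2\Delta$ times.
* **(S3)** The three vertices of a Farey triangle separate the four holes into pairs in the three possible ways.

## 3. Proof of Theorem A

Write $\mathcal F=\mathcal P_Q=\mathcal P(Y)$. Build $\mathcal F$ from one triangle by attaching triangles one at a time, and order its vertices by age. The older neighbours of any vertex are then pairwise adjacent. This has two consequences.

* **(O1)** If two cliques share a vertex, their oldest vertices are equal or adjacent.
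* **(O2)** In any slope coordinates, we cannot have both $1$ older than $0$ and $-1$ older than $\infty$. Otherwise the younger of $0$ and $\infty$ would have the non-adjacent older neighbours $\pm1$.

Call a pants decomposition $P$ *ordinary* if $\pi(P)$ is a clique, and in that case put $K(P)=\pi(P)$.

Otherwise call $P$ *exceptional*. Then $P\cap Y$ contains two seams as in (S1). We call their slopes the *tips* of $P$. The tips have exactly two common neighbours, which are adjacent; let $K(P)$ be this pair. The two seams cut $Y$ into two annuli, so no third seam joining the same holes is disjoint from both. By (S1), every slope in $\pi(P)$ is therefore a tip or lies in $K(P)$.

Define $\rho(P)$ to be the oldest vertex of $K(P)$. If $P$ contains an essential curve of $Y$, then $\rho(P)$ is that curve. Hence $\rho$ fixes $\mathcal F$ and collapses every edge leaving $\mathcal F$.

Let $P,P'$ be adjacent and put $R=P\cap P'$. We must show that $\rho(P)$ and $\rho(P')$ are equal or adjacent. If $\pi(R)=\emptyset$, the move has support $Y$ and this is clear. By (O1) we may also assume that
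$$K(P)\cap K(P')=\emptyset.$$
After interchanging $P$ and $P'$ if necessary, some slope of $\pi(R)$ is then a tip of $P$. Choose coordinates in which this tip is $\infty$ and the other tip is $1/2$, so that $K(P)=\{0,1\}$. Number the holes of $Y$ so that the two seams join $h_1$ to $h_2$. We have $1/2\notin\pi(R)$, since otherwise $K(P')=K(P)$. Up to the symmetry $z\mapsto1-z$, two cases remain.

**Case 1: $0\in\pi(R)$.** Since $0\notin K(P')$, it is a tip of $P'$. Its neighbour $\infty\in\pi(P')$ then lies in $K(P')$, so $K(P')=\{\infty,-1\}$. The only non-adjacent possibility is $\rho(P)=1$ and $\rho(P')=-1$, which (O2) excludes.

**Case 2: $\pi(R)=\{\infty\}$.** By (S1), all arcs of $R\cap Y$ are parallel seams from $h_1$ to $h_2$. Adding the curve of slope $\infty$ to $R$ gives a pants decomposition that does not cross $h_3$ or $h_4$. So each of $h_3,h_4$ belongs to $R$ or to $\partial\Sigma$. Hence all arcs of $P'\cap Y$ end on $h_1\cup h_2$. Each meets the seam $v\subset P$ of slope $1/2$ at most twice.

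Suppose $P'$ is exceptional. Its tips are then $\infty$ and $j+1/2$ for some integer $j$. The curve of slope $j+1/2$ runs twice along the corresponding seam and once around each of $h_1,h_2$. It therefore meets $v$ at most 6 times, and (S2) gives $4|j|\le6$. So $K(P')=\{j,j+1\}$ meets $K(P)$, a contradiction.

Thus $P'$ is ordinary. If $\rho(P')=\infty$ we are done. Otherwise $\rho(P')$ is an integer $j\ne0,1$ that is older than $\infty$. By (S3), it is the slope of a wave based at $h_1$ or $h_2$. The curve of slope $j$ can be drawn as this wave together with an arc along its base hole, so it meets $v$ at most 3 times. Hence $|2j-1|\le3$, and by symmetry we may take $j=-1$. Now (O2) forces $\rho(P)=0$, which is adjacent to $-1$. ∎

## 4. Proof of Theorem B

Let $Z$ be the disc bounded by $c$, with holes $b_1,b_2,b_3$, and let $Y$ be its complement. Consider a path $P_0,\dots,P_L$ with $L\ge2$ in which only the endpoints contain $c$. It suffices to prove that $d_c(P_0,P_L)\le L-2$.

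Capping the two holes of $\{b_1,b_2,b_3\}$ other than $b_i$ gives a 1-Lipschitz forgetful map $f_i:\mathcal P(\Sigma)\to\mathcal P(Y)$ [ALPS, §3]. On $\mathcal P_c=\mathcal P(Y)\times\mathcal P(Z)$ it is the first projection. It collapses a move whenever some boundary component of the support becomes null-homotopic.

Define the *weight* of a move to be the fraction of the three maps $f_i$ that collapse it. Let $w$ be the total weight of the path. Averaging over $i$ gives
$$d_{\mathcal P(Y)}(P_0\cap Y,P_L\cap Y)\le L-w.\tag{1}$$

Let $\pi$ denote projection to $Z$. Let $\varphi(P)$ be the average, over $s\in\pi(P)$, of the Farey distance from $s$ to the single slope in $\pi(P_0)$.

The first and last moves do not change $\pi$. The support of each has on its boundary one hole $b_i$ and a curve surrounding the other two. So both moves have weight 1.

We claim that every other move $P\to P'$ changes $\varphi$ by at most its weight. Here $\pi(P)$ is a clique consisting of slopes of waves based at $c$. Such a wave has *type $i$* if it cuts off $b_i$ alone. The clique has at most one slope of each type. Let $U_i(P)$ be the component of $Z\setminus P$ containing $b_i$. Then:

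* If type $i$ is present, $U_i(P)$ is the annulus cut off by the innermost wave of that type.
* If type $i$ is absent, the frontier of $U_i(P)$ is a closed curve or two waves of different types. Its set of slopes is all of $\pi(P)$.

Moreover, $U_i(P)=U_i(P')$ unless $b_i$ lies on the boundary of the support. Let $e$ be the number of the holes $b_i$ on that boundary.

If $e=0$, then $\pi(P)=\pi(P')$.

If $e=1$, the weight is at least $2/3$. Say the hole is $b_1$, and suppose $\pi(P)\ne\pi(P')$. By the description above, types 2 and 3 are present in both cliques, with the same slopes. So each clique is either this common edge or a triangle containing it. The average over a triangle differs from the average over one of its edges by at most $1/3$. Thus $\varphi$ changes by at most $2/3$.

If $e\ge2$, the weight is 1. The support is not $Z$, so the two cliques share a slope. Two waves based at $c$ cannot have intersection number exactly one: they would cut $Z$ into four sectors, each containing a hole. So waves with distinct non-adjacent slopes cross at least twice. It follows that in $\pi(P)\times\pi(P')$ at most one pair is at distance 2, at least one is at distance 0, and all others are at distance at most 1. The average distance is at most 1, so $\varphi$ changes by at most 1.

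This proves the claim, and hence $d_{\mathcal P(Z)}(P_0\cap Z,P_L\cap Z)\le w-2$. Adding (1) gives $d_c(P_0,P_L)\le L-2$.

Finally, every curve on $S_{0,7}$ bounds a disc with two or three holes. The first case is covered by [ALPS]. Since $\mathcal P_Q=\bigcap_{c\in Q}\mathcal P_c$, every stratum of $\mathcal P(S_{0,7})$ is totally geodesic. ∎

## 5. Tools for the counterexamples

Suppose that $\Sigma'$ is a component of $\Sigma$ cut along a multicurve. Fixing a pants decomposition of the rest identifies $\mathcal P(\Sigma')$ with a stratum of $\mathcal P(\Sigma)$. This identification takes strata to strata, preserves their intrinsic metrics, and does not increase $d$. So counterexamples pass from $\Sigma'$ to $\Sigma$.

### Itineraries

An *itinerary* is a finite sequence of curves $\gamma_1,\dots,\gamma_r$. A path $(P_t)$ *follows* it if there are times $t_j$ with $\gamma_j\in P_{t_j}$, such that $t_i<t_j$ whenever $i<j$ and $\gamma_i$ crosses $\gamma_j$. The path follows it *in order* if we can take $t_1\le\dots\le t_r$.

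**Lemma 1.** *Let $P,P'\in\mathcal P_Q$, and fix an itinerary of curves disjoint from $Q$. Suppose that:*

1. *some path of length $\ell$ in $\mathcal P(\Sigma)$ from $P$ to $P'$ follows it in order;*
2. *every path in $\mathcal P_Q$ from $P$ to $P'$ that follows it has length at least $L$.*

*Then some $P''\in\mathcal P_Q$ satisfies $d(P,P'')\le\ell$ and $d_Q(P,P'')\ge L$.*

*Proof.* Write $\mathrm{Tw}_\gamma$ for the Dehn twist about $\gamma$. The annular distance $d_\gamma(\alpha,\beta)$ is defined for curves crossing $\gamma$ [MM, §2.4]. It satisfies the triangle inequality, it is uniformly bounded when $i(\alpha,\beta)\le2$, and $d_\gamma(\alpha,\mathrm{Tw}_\gamma^N\beta)\to\infty$ as $N\to\infty$. Every pants decomposition not containing $\gamma$ contains a curve crossing it. Therefore:

$(*)$ If $\alpha$ crosses $\gamma$ and $R$ is a pants decomposition, then for all large $N$, every path of length less than $L$ from a vertex containing $\alpha$ to $\mathrm{Tw}_\gamma^NR$ has a vertex containing $\gamma$.

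Put $R_r=P'$. For $j=r,\dots,1$, put $R_{j-1}=\mathrm{Tw}_{\gamma_j}^{N_j}R_j$. Here $N_j$ is chosen so that $(*)$ holds for $\gamma_j$, $R_j$ and every $\alpha\in P\cup\{\gamma_1,\dots,\gamma_r\}$ crossing $\gamma_j$. Let $P''=R_0$.

If a vertex of a path contains $\gamma$, we may apply a power of $\mathrm{Tw}_\gamma$ to all later vertices and obtain a path of the same length. Doing this to the path in (1) at times $t_r,\dots,t_1$ gives $d(P,P'')\le\ell$.

Suppose $d_Q(P,P'')<L$. We show by induction on $j$ that some path in $\mathcal P_Q$ of length less than $L$ from $P$ to $R_j$ follows $\gamma_1,\dots,\gamma_j$. The case $j=0$ is our assumption.

Given such a path for $j-1$, let $t$ be the largest $t_i$ for which $\gamma_i$ crosses $\gamma_j$, or $0$ if there is none. The vertex at time $t$ contains either $\gamma_j$ or one of the curves $\alpha$ above. By $(*)$, the curve $\gamma_j$ occurs at some time $t_j\ge t$. Apply $\mathrm{Tw}_{\gamma_j}^{-N_j}$ to all later vertices. This fixes every $\gamma_i$ with $t_i>t_j$, so the new path has the required properties.

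The case $j=r$ contradicts (2). ∎

### Dual graphs

The dual graph of a pants decomposition has a trivalent vertex for each pair of pants and a leaf for each hole. A *cherry* is a pair of leaves adjacent to the same vertex. An elementary move in a one-holed torus leaves the dual graph unchanged. By (S3), one in a four-holed sphere regroups the four half-edges around an edge. We call this regrouping a *move* of graphs.

**Lemma 2.** *Fix a graph with $v$ trivalent vertices and labelled leaves. For a sequence of at most $L$ moves, record the final graph and the set of all cherries that occur. There are at most $28^{v+2L}$ possible records.*

*Proof.* Give each trivalent vertex three numbered slots holding its half-edges. A move exchanges the contents of two slots at adjacent vertices. Given either of these vertices, the move is specified by one of at most 27 instructions: the slot of the connecting edge, and the two slots to exchange.

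Moves on disjoint pairs of vertices commute. Commuting them does not change the sequence of states of any vertex, so it preserves the record. Give a move level 1 if it shares no vertex with an earlier move. Otherwise its level is one more than the largest level of such an earlier move. Perform the moves level by level. Moves of the same level use disjoint vertices, and each move of level $h+1$ uses a vertex that was used at level $h$.

Describe level 1 by writing an instruction or a blank for each vertex, in a fixed order. Describe level $h+1$ by doing the same for each vertex used at level $h$. This takes at most $v+2L$ symbols from an alphabet of size 28, and we pad with blanks. ∎

For a planar surface the dual graph is a tree. A *clade* is the set of leaves on one side of an edge. A move regroups four clades, called its *branches*. Equivalently, a move detaches one branch and reattaches it to an adjacent edge of the remaining tree.

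For a set $S$ of leaves, let $T|S$ be the subtree of $T$ spanned by $S$, with vertices of degree two suppressed. A move *survives in $S$* if $S$ meets all four branches. In that case it induces a move of $T|S$. Otherwise it leaves $T|S$ unchanged.

## 6. Proof of Theorem C

Cutting $S_{g,n}$ along $g-1$ curves gives $S_{1,2g-2+n}$. We can then cut off pairs of pants, so it suffices to treat $S_{1,4}$.

Take the torus $(\mathbb R/4\mathbb Z)\times(\mathbb R/\mathbb Z)$ with holes $a_j$ at $(j,0)$, where indices are read modulo 4. Let $c$ be the horizontal curve $y=1/2$, and let $\delta_j$ be the vertical curve $x=j+1/2$. Let $\gamma_j$, $\eta_j$ and $\sigma_j$ surround the horizontal segments from $a_j$ to $a_{j+1}$, $a_{j+2}$ and $a_{j+3}$, respectively. Cutting along $c$ gives a sphere $Y$ with six holes $a_0,\dots,a_3,c^+,c^-$.

We apply Lemma 1 with $Q=\{c\}$, with $P=P'=\{\gamma_0,\eta_0,\sigma_0,c\}$, and with the itinerary $\gamma_0,\gamma_1,\dots,\gamma_r$, where $r=60m$.

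**The short path.** Let $D=\{\delta_0,\dots,\delta_3\}$, and let $D_j$ be its neighbour obtained by replacing $\delta_j$ with $\gamma_j$. The three moves
$$c\to\delta_3,\qquad \sigma_0\to\delta_2,\qquad \eta_0\to\delta_1$$
take $P$ to $D_0$. Continue along $D_0,D,D_1,D,\dots,D_r=D_0$, and then return to $P$. This path follows the itinerary in order and has length $2r+6$.

**The lower bound.** Consider a path in $\mathcal P(Y)$ that follows the itinerary. Consecutive curves cross, so $t_0<\dots<t_r$. Put $S=\{a_0,a_1,a_2,a_3,c^+\}$.

*Claim 1. Between $t_j$ and $t_{j+3}$, at least five moves survive in $S$.*

A tree on five leaves is determined by its two disjoint cherries, and a move keeps exactly one of them. At time $t_i$, one cherry is $\{a_i,a_{i+1}\}$. So at least one move survives between $t_i$ and $t_{i+1}$. If exactly one does, the cherry it keeps must be $\{a_{i+3},c^+\}$. This cannot happen in two consecutive intervals.

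The only remaining way to have fewer than five moves in three intervals is the pattern $1,2,1$. Take $j=0$. The trees at times $t_1$ and $t_2$ would have the cherries
$$\{a_1,a_2\},\{a_3,c^+\}\qquad\text{and}\qquad\{a_2,a_3\},\{a_1,c^+\}.$$
Each cherry of the first tree shares exactly one leaf with each cherry of the second. So the two trees have no common neighbour, and the pattern is impossible.

*Claim 2. Between $t_j$ and $t_{j+5}$, at least two moves do not survive in $S$.*

The moves that do not survive are those with $\{c^-\}$ as a branch. Only these change the pair of pants containing $c^-$.

The only curve of $Y$ crossing none of $\gamma_i,\gamma_{i+1},\gamma_{i+2}$ is $\sigma_i$, and it crosses $\gamma_{i+3}$. Hence the pair of pants containing $c^-$ persists through at most three consecutive times $t_i$. If it persists through three, then $\{c^+,c^-\}$ is a cherry.

If the claim failed, there would be exactly one such move, with three of the six times on either side of it. Then $\{c^+,c^-\}$ would be a cherry both before and after a move with branch $\{c^-\}$. This is impossible.

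By the two claims, the path has length at least $5r/3+2r/5=124m$. Lemma 1 completes the proof. ∎

## 7. Proof of Theorem D

Let $k$ be large and even. Let $\mathcal G$ be the set of simple graphs on $\{1,\dots,k\}$ that are the union of a Hamiltonian cycle and a perfect matching. Each has at most $3k/2$ edges. Each arises from at most $2k\cdot3^{3k/2}$ pairs consisting of an ordering of the vertices and a matching. Therefore
$$|\mathcal G|\ge k!\,k^{k/2}e^{-O(k)}.\tag{2}$$

Thicken $G\in\mathcal G$ to an oriented surface $F$, with a disc for each vertex and a band for each edge. Its genus $h$ satisfies $2h\le k/2+1$. Let $Y_G$ be $F$ with a hole $a_v$ in each vertex disc. Glue a mirror copy of $F$, without these holes, to $Y_G$ along $\partial F$. The result $\Sigma_G$ has $k$ holes and genus at most $k/2+1$. Since $F$ is not a disc, $\mathcal P(Y_G)$ is a stratum $\mathcal P_Q$ of $\mathcal P(\Sigma_G)$.

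For an edge $e=uv$, let $\gamma_e\subset Y_G$ surround the arc from $a_u$ to $a_v$ along $e$.

**The curves $\gamma_e$ are all close to one vertex of $\mathcal P(\Sigma_G)$.** Let $\delta_e$ be the double of an arc across the band $e$. These curves cut $\Sigma_G$ into one piece for each vertex $v$, namely a sphere with $\deg v+1\in\{3,4\}$ holes.

In a four-holed piece, each edge $e$ at $v$ determines a curve surrounding $a_v$, $\delta_e$ and the half-edge between them. These three curves form a Farey triangle. Choose one of them in each four-holed piece. Together with the $\delta_e$, this gives a pants decomposition $P_*$.

Given $e$, at most two moves select the curves corresponding to $e$ at its two ends. A third move replaces $\delta_e$ by $\gamma_e$. So $\gamma_e$ occurs within distance 3 of $P_*$.

**For some $G$, visiting them within $\mathcal P(Y_G)$ is expensive.** Let $\lambda(G)$ be the least length of a path in $\mathcal P(Y_G)$ in which every $\gamma_e$ occurs. Put $\lambda=\max_G\lambda(G)$.

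The dual graph at the start of such a path is connected, has at most $3k/2$ trivalent vertices, and has first Betti number $h$. Exactly $k$ of its leaves carry labels $a_v$. Cutting $h$ edges turns it into a tree. There are $e^{O(k)}$ choices for this unlabelled tree and for which of its leaves are to be labelled or reglued. There are $k!$ labellings, and at most $(2h)^h$ regluings. So, as $G$ varies, there are at most $k!\,k^{k/4}e^{O(k)}$ initial graphs.

For each initial graph, Lemma 2 allows $e^{O(k+\lambda)}$ sets of cherries. Each set has at most $3k/2+2\lambda$ elements, and the edge set of $G$ is a subset of one of them. Hence
$$|\mathcal G|\le k!\,k^{k/4}e^{O(k+\lambda)}.$$
Comparing with (2) gives $\lambda\ge\varepsilon_0k\log k$ for an absolute constant $\varepsilon_0>0$.

Fix $G$ with $\lambda(G)=\lambda$. Its line graph is connected, so it has a closed walk of length at most $3k$ through all its vertices. Repeat this walk $m$ times to obtain an itinerary of curves $\gamma_e$ in which consecutive curves cross.

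Fix $P\in\mathcal P_Q$. Some loop at $P$ of length at most $18km+O_G(1)$ follows this itinerary in order. Every path in $\mathcal P_Q$ that follows it has length at least $m\lambda$. For all large $m$, Lemma 1 gives pairs with
$$d\le19km,\qquad d_Q\ge\varepsilon_0km\log k.$$

Finally, take $k=2\lfloor g/4\rfloor$. Then $\Sigma_G$ is a component of $S_{g,n}$ cut along a multicurve, and the theorem follows. ∎

## 8. Proof of Theorem E

We will split the holes of a sphere into two sets $A$ and $B$. We first construct a task for trees on $A$, with an almost exact lower bound on its length. We then show that, by mixing $A$ and $B$, we can perform this task and also rearrange $B$ at little extra cost.

### 8.1 Charging moves to leaves

Consider a path of trees. Let $S$ be a set of at least four leaves, and let $x\in S$. A move is *charged to $x$ in $S$* if it survives in $S$ but not in $S\setminus\{x\}$. If we delete leaves one at a time, the moves charged at different deletions are distinct.

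In $T|S$, the vertex adjacent to $x$ divides $S\setminus\{x\}$ into two clades. The moves charged to $x$ are exactly those that change this partition. A cherry not containing $x$ lies within one part. We obtain two rules.

* **(C1)** A move that destroys a cherry of $T|S$ containing $x$ is charged to $x$ in $S$.
* **(C2)** Suppose that the cherries of $T|S$ that avoid $x$ and occur during some time interval form a connected graph on $S\setminus\{x\}$. Then some move in that interval is charged to $x$ in $S$.

To *stack* leaves $z_1,\dots,z_m$ on a clade $E$ means to attach them so that every $E\cup\{z_1,\dots,z_j\}$ is a clade. The leaf $z_1$ is at the bottom and $z_m$ is on top.

### 8.2 The task on $A$

Fix $k\ge6$ and $N\ge1$, and put $W=\{p,q,a_1,\dots,a_k\}$. Let
$$i_0,i_1,\dots,i_r=1,2,\dots,k,k-1,\dots,1,2,\dots,1$$
consist of $2kN$ *sweeps*, alternately increasing and decreasing. Put $V=2kN(2k-3)$.

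**Lemma 3.** *A path of trees on $W$ in which the cherries $\{p,a_{i_j}\}$ occur in order has length at least $V$.*

*Proof.* By symmetry, consider an increasing sweep. By (C2), one of its moves is charged to $q$ in $W$. For $j\le k-2$, put $S_j=\{p,a_j,\dots,a_k\}$. A move destroys the cherry $\{p,a_j\}$ of $T|S_j$ before the visit to $a_{j+1}$. By (C1), it is charged to $a_j$ in $S_j$. By (C2), so is some later move of the sweep. This gives $1+2(k-2)=2k-3$ distinct moves in each sweep. ∎

Introduce $\nu=V(r+1)$ new leaves $x_{j,m}$, for $0\le j\le r$ and $1\le m\le V$. We call them *tokens* and order them lexicographically. The *owner* of $x_{j,m}$ is $a_{i_j}$. Let $A$ consist of $W$ and the tokens.

Define a tree $T_0$ on $A$ as follows. Start with the tree on $a_1,\dots,a_k$ that has an edge $e_j$ cutting off $\{a_1,\dots,a_j\}$ for each $2\le j\le k-2$. Let $l_j$ be its edge at $a_j$. Attach $p$ to $l_1$ and $q$ to $e_2$. Then stack all the tokens on $p$ in decreasing order, so that the first token is on top.

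**Lemma 4.** *Let $U$ be obtained from any tree on $W$ by stacking on each $a_i$ its tokens in increasing order. Then every path from $T_0$ to $U$ has length at least $V+\nu$.*

*Proof.* Starting from $W$, add the tokens one at a time, in batches $m=1,\dots,V$. Within batch $m$, use the order $x_{r,m},\dots,x_{0,m}$. Let $S_x$ be the set obtained just after adding $x$, and let $c_x$ be the number of moves charged to $x$ in $S_x$. The length of the path is $\sum c_x$ plus the number of moves surviving in $W$.

Consider the partition at $x=x_{j,m}$ in $T|S_x$. At the start, one part $D$ consists of $p$ and the tokens of $S_x$ greater than $x$. At the end, one part $D'$ satisfies $D'\cap W=\{a_{i_j}\}$. These partitions differ, so $c_x\ge1$. If every batch contains a token with $c_x\ge2$, we are done.

Otherwise, fix a batch $m$ in which every $c_x$ equals 1. Let $t_j$ be the time just before the unique move charged to $x=x_{j,m}$. In $T|S_x$, the branches of this move include $\{x\}$, one part of the initial partition, and one part of the final partition. These two parts are disjoint. Intersecting with $W$ shows that they must be $D$ and $D'$. Hence $\{p,a_{i_j}\}$ is a cherry of $T|W$ at time $t_j$.

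For $j<r$, put $x'=x_{j+1,m}$. This token lies in $D$, so $\{p,x'\}$ is a cherry of $T|(W\cup\{x'\})$ at time $t_j$. At all times after $t_{j+1}$, that restriction has the cherry $\{a_{i_{j+1}},x'\}$ instead. Thus $t_j\le t_{j+1}$. By Lemma 3, at least $V$ moves survive in $W$. ∎

Call the sequence $\{p,a_1\},\dots,\{p,a_k\},\{p,q\}$ a *round*. Let $\mathcal I$ be the following list of pairs:

* **(I)** for each $i$, the pairs $\{a_i,x\}$, as $x$ runs through the tokens of $a_i$ in increasing order;
* **(II)** four rounds;
* **(III)** the list (I) reversed;
* **(IV)** one more round.

A path of trees *follows* $\mathcal I$ if the pairs occur as cherries at chosen times that respect the order of any two pairs sharing exactly one leaf.

**Lemma 5.** *Every path $(T_t)$ starting at $T_0$ and following $\mathcal I$ has length at least $V+6\nu$.*

*Proof.* Let $\tau$ be the time at which the second round ends.

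*Before $\tau$.* Call a token *visited* from the time of its pair in (I) onward. Define decreasing sets $A_t$, with $A_0=A$, as follows. If the move from time $t$ to time $t+1$ destroys a cherry of $T_t|A_t$ formed by a visited token $x$ and its owner, put $A_{t+1}=A_t\setminus\{x\}$. Otherwise put $A_{t+1}=A_t$. This is well defined because a move destroys at most one cherry.

By induction, every visited token in $A_t$ forms a cherry with its owner in $T_t|A_t$. It follows that the tokens of each owner are removed in increasing order, and that all tokens are removed by the end of the first round.

Suppose $x$ is removed by the move at time $t$. By (C1), this move is charged to $x$ in $A_t$. During $[t+1,\tau]$, every other token of $A_t$ forms a cherry with its owner in the restriction to $A_t$. This happens at time $t+1$ if the token was already visited, and at its visit otherwise. The second round also lies in this interval. So (C2) gives a second move charged to $x$ in $A_t$. Altogether we obtain $2\nu$ distinct moves $T_u\to T_{u+1}$ before $\tau$ that do not survive in $A_{u+1}$.

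Let $U_t$ be obtained from $T_t|A_t$ by stacking the removed tokens on their owners, in order of removal. A token forms a cherry with its owner just before it is removed. Hence $U_t$ and $U_{t+1}$ are obtained from $T_t|A_{t+1}$ and $T_{t+1}|A_{t+1}$ by adding the same stacks. So $(U_t)$ is a path with at least $2\nu$ stationary steps, from $T_0$ to a tree as in Lemma 4. Therefore $\tau\ge V+3\nu$.

*After $\tau$.* Run the same removal procedure backward from the end of the path. Use (III) in place of (I), and the fourth and third rounds in place of the first and second. Each token $x$ is removed from some set $S_x$. As above, two moves between $\tau$ and the time of its pair in (III) are charged to $x$ in $S_x$.

After that time, the cherry $\{a_i,x\}$ of $T|S_x$ must be destroyed before $\{p,a_i\}$ occurs in (IV). By (C1), this gives a third move charged to $x$ in $S_x$. So there are at least $3\nu$ moves after $\tau$. ∎

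### 8.3 Rearranging $B$ along the way

Let $B=\{b_0,\dots,b_k,y_1,\dots,y_N\}$, and fix a word $\omega\in\{2,\dots,k-2\}^N$. Call a clade *pure* if it lies in $A$ or in $B$. Terms written $O_k(1)$ depend only on $k$.

Obtain a tree $T^*$ from $T_0$ by replacing $q$ with the cherry $\{q,b_0\}$ and each $a_i$ with the cherry $\{a_i,b_i\}$. Call these $k+1$ cherries the *bases*. Then stack $y_N,\dots,y_1$ on the base $\{q,b_0\}$. We build a path through $T^*$ in four stages.

**Stage 1.** We describe this stage backward from $T^*$. Move $q$ up past the $N$ leaves $y_m$, so that these leaves and $b_0$ form a clade. Then move each other $b_i$ to the top of that clade. After $N+O_k(1)$ moves we reach a tree $T^-$ in which $B$ is a clade. It is independent of $\omega$, and $T^-|A=T_0$.

**Stage 2.** Starting at $T^*$, move $p$, together with its stack, through the $2kN$ sweeps. An increasing sweep uses the route
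$$l_1,\ l_2,\ e_2,\ l_3,\ e_3,\ \dots,\ e_{k-2},\ l_{k-1},\ l_k,$$
and a decreasing sweep uses its reverse. Here $l_i$ means the edge above the current stack on the base $\{a_i,b_i\}$. At visit $j$, transfer $x_{j,1},\dots,x_{j,V}$ to the top of their owner's stack. Each transfer takes one move.

The route has $2k-4$ steps. The stack containing $q$ is attached to some edge $e_j$, and passing it costs one more move. We may spend that move differently. In an increasing sweep with $j\ge3$, wait until $p$ is on $l_j$, and move the stack containing $q$ from $e_j$ to $e_{j-1}$. Then $p$ no longer needs to pass it. Symmetrically, in a decreasing sweep with $j\le k-3$, we may move it to $e_{j+1}$. Call these moves *shifts*. In either case a sweep costs $2k-3$ moves, apart from the transfers.

During the $m$-th block of $2k$ sweeps, use shifts to bring $q$ to $e_{\omega_m}$. At the end of the block, transfer $y_m$ to the top of the stack containing $a_{\omega_m}$, in two moves.

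This stage takes $V+\nu+2N$ moves and never destroys a base.

**Stage 3.** Move each $a_i$ alone up through its stack. At each token, move it onto the token's edge and then off again, using two moves. At each $y_m$, use one move to pass. This performs (I) in $2\nu+N$ moves.

Each $a_i$ is now on top of its stack, and the stacks on $p$ and $q$ are empty. So $p$ can perform (II) in $O_k(1)$ moves. Then reverse the motions of the $a_i$, which performs (III) in $2\nu+N$ moves.

**Stage 4.** Process each stack from the bottom, collecting its tokens into one clade and its $B$-leaves into another. The processed part has the form $((a_i,B'),A')$, where $B'\subset B$ and $A'$ consists of tokens. Initially $B'=\{b_i\}$ and $A'$ is absent. The next leaf joins $A'$ in at most one move if it is a token. Otherwise it joins $B'$ in at most two moves. This costs at most $\nu+2N$ in total.

Now $O_k(1)$ further moves let $p$ perform (IV), and then gather the clades
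$$B_i=\{b_i\}\cup\{y_m:\omega_m=i\}\qquad(0\le i\le k)$$
into a single clade $B$. Call the resulting tree $T^+_\omega$.

The whole path from $T^-$ to $T^+_\omega$ visits the pairs of $\mathcal I$ in order. Its length is at most
$$V+6\nu+7N+O_k(1).\tag{3}$$
Every move other than a shift has a pure branch.

The tree $T^+_\omega|B$ determines $\omega$, because $B_i$ is its largest clade containing $b_i$ and no other $b_j$. So there are $(k-3)^N$ such trees. By Lemma 2, at most $28^{17N+k}$ trees lie within $8N$ moves of $T^-|B$. Fix $k=28^{18}+3$. For every $N>k$, we can then choose $\omega$ so that
$$T^-|B\ \text{ and }\ T^+_\omega|B\ \text{ are more than $8N$ moves apart.}\tag{4}$$

### 8.4 Lifting to the pants graph

Let $\Sigma$ be a sphere with holes $A\sqcup B$, and let the equator $c$ separate $A$ from $B$. Call a curve *tidy* if it meets $c$ at most twice. Call a pants decomposition tidy if all its curves are. A tidy curve that cuts off a pure set of holes is disjoint from $c$, since otherwise the two curves would form a bigon.

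**Lemma 6.** *Let $P$ be tidy, and consider a move of its dual tree. It is induced by an elementary move to a tidy pants decomposition in either of the following cases:*

1. *one branch is pure;*
2. *$c$ passes through the four discs containing the branches, and the new tree pairs discs that are consecutive along $c$.*

*Proof.* Let $X$ be the four-holed sphere corresponding to the move. If $c$ misses its interior, every curve in $X$ is tidy. Otherwise, since $c$ meets each complementary disc in at most one arc, (S1)–(S3) give the following possibilities in suitable coordinates.

| $c\cap X$ | Tidy slopes in $X$ |
|---|---|
| a curve, a wave, or two parallel seams, of slope $\infty$ | $\infty$ and all integers |
| two seams of slopes $1,-1$ | $0,\infty,1,-1$ |
| a cycle of three seams, of slopes $0,1,\infty$ | $0,1,\infty$ |
| a cycle of four seams, of slopes $0,\infty,0,\infty$ | $0,\infty$ |

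Except in the last row, every tidy slope lies in a triangle of tidy slopes, so (S3) provides the required move. In the last row no branch is pure. The two tidy slopes are then adjacent, and they give the two pairings of consecutive discs. ∎

The tree $T^*$ is dual to a tidy pants decomposition whose base discs meet $c$ in the cyclic order $b_0,b_1,\dots,b_k$. To see this, note that the tree spanned by the bases is planar for that order. Represent its edges by disjoint chords of a disc, and double the disc along its boundary $c$. Put one hole on each side of $c$ in each base disc. Finally, insert each remaining pure clade in a small disc on its own side of $c$, between parallel copies of the appropriate curve.

Starting from this decomposition, use Lemma 6 to lift the path of §8.3 in both directions. Every move other than a shift satisfies condition (1). The base curves persist throughout Stage 2. The four branches of a shift contain, respectively, the bases with indices
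$$\{0\},\qquad\{1,\dots,j-1\},\qquad\{j\},\qquad\{j+1,\dots,k\}$$
for some $j$. A shift pairs the first branch with the second or the fourth, so it satisfies condition (2).

We obtain a path whose length is bounded by (3). Its endpoints $P^-$ and $P^+$ each contain a tidy curve cutting off $B$, and such a curve must be $c$. The pairs of $\mathcal I$ are realized along the path, in order, by curves disjoint from $c$. Take these curves as the itinerary.

Now consider any path in $\mathcal P_c$ from $P^-$ to $P^+$ that follows this itinerary. Curves surrounding two pairs with exactly one common hole must cross. So the restriction of the path to $A$ follows $\mathcal I$, and by Lemma 5 at least $V+6\nu$ moves survive in $A$. By (4), at least $8N$ moves survive in $B$. No move survives in both, because its support lies on one side of $c$.

Lemma 1 therefore gives two vertices of $\mathcal P_c$ with
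$$d\le V+6\nu+7N+O_k(1),\qquad d_c\ge V+6\nu+8N.$$
For large $N$, the first bound is smaller than the second. Fix such an $N$ and put $n_0=|A|+|B|$. The counterexample passes to every sphere with more holes, as noted in §5. ∎

## References

[A] J. Aramayona, *Simplicial embeddings between pants graphs*, arXiv:0901.1745.

[ALPS] J. Aramayona, C. Lecuire, H. Parlier, K. J. Shackleton, *Convexity of strata in diagonal pants graphs of surfaces*, Publ. Mat. 57 (2013), 219–237.

[APS1] J. Aramayona, H. Parlier, K. J. Shackleton, *Totally geodesic subgraphs of the pants complex*, Math. Res. Lett. 15 (2008), 309–320.

[APS2] J. Aramayona, H. Parlier, K. J. Shackleton, *Constructing convex planes in the pants complex*, Proc. Amer. Math. Soc. 137 (2009), 3523–3531.

[E] J. L. Estévez, *Large flats in the pants graph*, arXiv:1306.3170.

[GPY] L. Guth, H. Parlier, R. Young, *Pants decompositions of random surfaces*, Geom. Funct. Anal. 21 (2011), 1069–1090.

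[LTZ] M. Li, J. Tromp, L. Zhang, *On the nearest neighbour interchange distance between evolutionary trees*, J. Theoret. Biol. 182 (1996), 463–467.

[MM] H. Masur, Y. Minsky, *Geometry of the complex of curves II: Hierarchical structure*, Geom. Funct. Anal. 10 (2000), 902–974.

[STT] D. Sleator, R. Tarjan, W. Thurston, *Short encodings of evolving structures*, SIAM J. Discrete Math. 5 (1992), 428–450.

[TZ] S. Taylor, A. Zupan, *Products of Farey graphs are totally geodesic in the pants graph*, arXiv:1307.7268.
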